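\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Kbar}{\bar{K}}
\newcommand{\hh}{\hat{h}}
\numberwithin{equation}{section}

\begin{document}

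\title{Sharp height bounds in the geometric Mordell--Lang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the N\'eron--Tate heights of the rational points on a subvariety of an abelian variety over a complex function field, away from its special subvarieties. The bound is linear in the height of the defining equations, in the degree of the polarization, and in the Euler characteristic of the base, with a constant depending only on the dimension. Its dependence on the degree and the height of the equations is optimal.
\end{abstract}

\maketitle

\section{Introduction}

In 1963 Yu.~Manin \cite{ma} published his proof of the Mordell conjecture over complex function fields. Unlike its counterpart over number fields, this theorem has long been known in a quantitative form. By the work of A.~Parshin \cite{pa}, S.~Arakelov \cite{ar}, L.~Szpiro \cite{sz}, H.~Esnault and E.~Viehweg \cite{ev} and P.~Vojta \cite{vo}, the height of a rational point on a curve of given genus $\geq 2$ is bounded linearly in the genus of the base and the number of singular fibers.

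The generalization to subvarieties $X$ of abelian varieties is the geometric Mordell--Lang theorem of A.~Buium \cite{bu92} and E.~Hrushovski \cite{hr}. It says that the rational points of $X$ lie in finitely many special subvarieties. The effective Mordell--Lang problem asks for a bound on the heights of these subvarieties, and in particular of the isolated rational points, in terms of the equations of $X$. In this paper we solve that problem over complex function fields, up to a constant depending only on the dimension. The answer is that rational points are no higher than B\'ezout's theorem would allow them to be if they were irreducible components of $X$.

Let $B$ be a smooth projective connected complex curve of genus $q$, with function field $K$. Let $S\subset B$ be a finite set such that
\[ \chi=2q-2+\#S \]
is positive, and let $K_S\subset\Kbar$ be the maximal extension of $K$ unramified outside $S$. Let $A$ be an abelian variety of dimension $g\geq 1$ over $K$ with good reduction outside $S$. The group $A(K_S)$ is divisible and contains all torsion points. Let $L$ be a symmetric ample line bundle on $A$. A subvariety $Y$ of $A_{\Kbar}$ has a degree $\deg_L Y$ and a N\'eron--Tate height $\hh_L(Y)$, which we do not divide by the degree. A non-zero global section $s$ of $L$ has the height
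\begin{equation}\label{heightsection}
h(s)=\sum_{v\in B}\log\,\sup\|s\|_v ,
\end{equation}
where $\|\cdot\|_v$ is the canonical metric. These notions are recalled in Section~\ref{sec:heights}.

Following \cite{hr}, we call an irreducible subvariety $Y\subset A_{\Kbar}$ \emph{special} if $Y=a+\rho^{-1}(Y_0)$, where $a\in A(\Kbar)$, where $\rho$ is a homomorphism from an algebraic subgroup of $A_{\Kbar}$ to the base change of a complex abelian variety $A_0$, and where $Y_0\subset A_0$ is a subvariety defined over $\cc$. If $A_{\Kbar}$ has no isotrivial factor, the special subvarieties are the translates of abelian subvarieties. For a closed subset $X\subset A$ we write $X^\circ$ for the set of points of $X(\Kbar)$ that lie on no special subvariety of positive dimension contained in $X$. Our main result reads as follows.

\begin{thm}\label{main}
Let $X\subsetneq A$ be the common zero locus of non-zero sections $s_1,\dots,s_l$ of $L$ with $h(s_i)\leq H$. Let $\Gamma\subset A(K_S)$ be a subgroup of finite rank $r$. Then $X\cap\Gamma$ is covered by finitely many special subvarieties $Y_j\subset X_{\Kbar}$ satisfying
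\begin{equation}\label{mainineq}
\sum_j\deg_L Y_j\leq c\,\deg_L A ,\qquad
\sum_j\hh_L(Y_j)\leq c\,(H+\chi)\deg_L A .
\end{equation}
The constant $c$ depends only on $g$ and $r$.
\end{thm}

Taking for $\Gamma$ the group generated by one point removes the dependence on the rank.

\begin{cor}\label{points}
There is a constant $c(g)$, depending only on $g$, with the following properties.\\
(a) For $X$ as in Theorem~\ref{main}, every $P\in X^\circ\cap A(K_S)$ satisfies
\[ \hh_L(P)\leq c(g)\,(H+\chi)\deg_L A . \]
(b) Let $\Theta\subset A$ be a symmetric effective divisor defining a principal polarization. Then every $P\in\Theta^\circ\cap A(K_S)$ satisfies $\hh_{\oo(\Theta)}(P)\leq c(g)\,\chi$.
\end{cor}

Part (b) has the same form as the classical inequality for curves. To see that part (a) is sharp we fix the abelian variety and let the equations vary. The height of a homogeneous polynomial is the Weil height of its vector of coefficients. For $P\in A(\Kbar)$ we let $d(P)$ be the genus of $K(P)$ divided by $[K(P):K]$.

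\begin{thm}\label{fixed}
Let $A\subset\PP^n_K$ be an abelian variety of dimension $g\geq1$ such that $L=\oo(1)|_A$ is symmetric. There is a constant $c$, depending only on $K$ and $A\subset\PP^n_K$, such that the following hold.\\
(a) Let $X$ be cut out in $A$ by forms over $K$ of degree $\nu\geq1$ and height at most $H$. Then every $P\in X^\circ$ satisfies
\[ \hh_L(P)\leq c\,\nu^{g-1}\bigl(H+\nu+d(P)\bigr) . \]
(b) Let $\nu\geq1$, and let $P\in A(K)$ satisfy $\hh_L(P)\geq\nu^g$. Then there is a form of degree $\nu$ over $K$, vanishing at $P$ but not on $A$, whose height $H$ satisfies
\[ \nu^{g-1}(H+\nu)\leq c\,\hh_L(P) . \]
(c) Assume that $A$ is geometrically simple and not isotrivial. Let $X\subsetneq A$ be a geometrically irreducible subvariety over $K$ of dimension $m$. Then every $P\in X(K)$ satisfies
\[ \hh_L(P)\leq c\,(\deg_L X)^{m/(g-m)}\bigl(\hh_L(X)+\deg_L X\bigr) . \]
\end{thm}

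If $A$ is geometrically simple and not isotrivial, then $X^\circ=X(\Kbar)$ for all $X\subsetneq A$. If moreover $A(K)$ is infinite, part (b) shows that the bound in part (a) is attained up to a constant factor, for every $\nu$ and for arbitrarily large $H$. We point out two limitations. The constant in Theorem~\ref{main} is derived from equations for the universal abelian variety, and we have not computed it. Also, the proof uses a derivation of $K$ throughout, and gives nothing over number fields.

We compare these results with earlier work. For a fixed $X$ containing no translate of a non-zero abelian subvariety, the boundedness of the height on $X(K)$ goes back to M.~Raynaud \cite{ra}. Related recent work includes that of J.~Xie and X.~Yuan \cite{xy} on the geometric Bombieri--Lang conjecture, of G.~Gao \cite{ga} on gcd and abc inequalities, and of L.~Liu \cite{li} on Mordell--Lang plus Bogomolov. The \emph{number} of special subvarieties has been bounded, in various settings, by Buium \cite{bu93}, by Hrushovski and A.~Pillay \cite{hp}, by G.~Binyamini \cite{bi}, and by Z.~Gao, T.~Ge and L.~K\"uhne \cite{ggk}. The first inequality in (\ref{mainineq}) is of that kind, and we do not try to match the known dependence on $r$. Our contribution is the second inequality. To our knowledge, no height bound with the optimal dependence on the equations was known for subvarieties of arbitrary dimension.

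The proof takes place on the universal vector extension of $A$, as in the differential algebraic approach of Manin and Buium. After adding $r$ auxiliary coordinates, all points of $\Gamma$ become integral curves of a single vector field $D$. Those that lie on $X$ are contained in the zero locus $V(I)$ of the ideal $I$ generated by all iterated derivatives $D^jf_i$ of the equations of $X$. By the theorem of Buium and Hrushovski, the components of $V(I)$ project to special subvarieties. We have to bound their heights, and there are three points to settle.

First, the poles of $D$ must be bounded independently of $\Gamma$. We achieve this by replacing the generators of $\Gamma$ by division points, which makes their heights small at the cost of a covering of $B$ that is \'etale outside $S$. Second, the number of derivatives needed to cut out $V(I)$ is not bounded in terms of the dimension. We show that the components of $V(I)$ are nevertheless \emph{distinguished subvarieties} of the ideal generated by a bounded number of derivatives. This is an algebraic form of an idea of Binyamini \cite{bi}, who works with limits of perturbed complete intersections. Distinguished subvarieties obey a B\'ezout inequality, as in the work of L.~Ein and R.~Lazarsfeld \cite{el}, and on a model over $B$ that inequality controls heights. Third, the degree of $L$ must enter only linearly. For this we write a power of $L$ as a pullback from a principally polarized abelian variety, and we check that the poles of $D$ do not get worse along the isogeny.

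The contents are as follows. Sections~\ref{sec:heights} and~\ref{sec:vector} recall known facts on canonical heights, universal vector extensions and special subvarieties. In Section~\ref{sec:universal} we compare $A$ with the universal family. Section~\ref{sec:poles} treats the poles of iterated derivatives, and Section~\ref{sec:bezout} contains the B\'ezout inequality. We prove Theorem~\ref{main} in Section~\ref{sec:proof}, and we deduce the remaining statements in Section~\ref{sec:consequences}.

\section{Canonical heights}\label{sec:heights}

We refer to \cite{gu} and \cite{zh} for the material in this section. For $v\in B$ we normalize the absolute value by $|a|_v=\exp(-\ord_v a)$. Choose a rigidification of $L$ at the origin. The canonical metric $\|\cdot\|_v$ is the unique bounded metric on $L$ over $A(\Kbar_v)$ for which the rigidified isomorphism $[2]^*L\cong L^{\otimes4}$ is an isometry. It is obtained from any model metric by Tate's limit process, and it is compatible with tensor powers and with pullback along homomorphisms.

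Let $Y\subset A$ be an integral subvariety of dimension $m$. Its height $\hh_L(Y)$ is the degree of the Deligne pairing of $m+1$ copies of $L|_Y$, equipped with their canonical metrics. For a subvariety defined over a finite extension of $K$ one divides by the degree of the extension. One has
\[ \hh_L(Y)\geq0 ,\qquad \hh_{L^{\otimes a}}(Y)=a^{m+1}\hh_L(Y) ,\qquad \hh_L(A)=0 , \]
and for points one recovers the usual quadratic N\'eron--Tate height. The degree and the height of an integral subvariety over $K$ are the sums of those of its geometric components. The formula for a change of metric gives the following comparison.

\begin{prop}\label{compare}
Let $(\cA,\cL)$ be a projective model of $(A,L)$ over $B$, with $\cL$ nef. Assume that at each $v$ the logarithm of the quotient of the model metric and the canonical metric has absolute value at most $\kappa_v$. Then for every integral subvariety $Y\subset A$ of dimension $m$, with closure $\bar Y$ in $\cA$, we have
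\[ \bigl|\hh_L(Y)-(\cL^{m+1}\cdot\bar Y)\bigr|\leq(m+1)\deg_L Y\sum_v\kappa_v . \]
\end{prop}

By the product formula, the number $h(s)$ in (\ref{heightsection}) does not depend on the rigidification, and it is unchanged when $s$ is multiplied by an element of $K^*$. Evaluation at a torsion point shows that $h(s)\geq0$. Clearly $h(s^{\otimes a})=a\,h(s)$.

Let $K'\subset K_S$ be a finite extension of $K$. If we take $K'$ as the ground field and replace $S$ by its inverse image, then $\chi$ and all heights are multiplied by $[K':K]$, while the degrees and the field $K_S$ are unchanged. Thus Theorem~\ref{main} is insensitive to such an extension.

\section{Universal vector extensions and special subvarieties}\label{sec:vector}

We need two known results from differential algebraic geometry. Let $\fA\to T$ be an abelian scheme of relative dimension $g$ over a smooth complex variety. Its universal vector extension $\fG\to T$ is a smooth commutative group scheme, which is an extension of $\fA$ by a vector group of rank $g$. The first result is the existence of Grothendieck's connection on $\fG$; see \cite{mm}, and the accounts in \cite{bp} and \cite{bo}.

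\begin{prop}\label{connection}
There is an algebraic $1$-form $\theta$ on the total space $\fG$, with values in the pullback of $\Lie(\fG/T)$, which restricts to the Maurer--Cartan form on each fiber, and whose pullback along the addition $\fG\times_T\fG\to\fG$ is the sum of its pullbacks along the two projections.
\end{prop}

Analytically the fibers of $\fG$ are $H_1(\fA_t,\cc)/H_1(\fA_t,\zz)$, and $\theta$ is the derivative of a local logarithm for the Gauss--Manin connection.

Assume that $T$ has \'etale coordinates $u_i$ and that $\Lie(\fG/T)$ is free, and write $\theta=(\theta_1,\dots,\theta_{2g})$. The forms $du_i,\theta_j$ are a basis of $\Omega^1_{\fG/\cc}$. Let $U_i,V_j$ be the dual basis of vector fields. Let $\cK\supset\cc$ be a field with a $\cc$-linear derivation $\partial$, and let $\tau\in T(\cK)$. For $Q\in\fG(\cK)$ above $\tau$ we put
\[ \ell(Q)=\langle Q^*\theta,\partial\rangle\in\cK^{2g} . \]
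By Proposition~\ref{connection} the map $\ell$ is a homomorphism on the fiber above $\tau$. For every function $f$ on $\fG$ that is regular at $Q$, the chain rule reads
\begin{equation}\label{chain}
\partial\bigl(f(Q)\bigr)=\sum_i\partial\bigl(u_i(\tau)\bigr)\,(U_if)(Q)+\sum_j\ell_j(Q)\,(V_jf)(Q) .
\end{equation}

The second result is the differential form of the Mordell--Lang theorem, due to Buium \cite{bu92} and Hrushovski \cite{hr}. A short proof is given by Pillay in \cite{pi}.

\begin{thm}\label{buiumhrushovski}
Let $\cK$ be a differentially closed field with field of constants $\cc$. Let $A$ be an abelian variety over $\cK$, and let $\Lambda\subset A(\cK)$ be a definable subgroup of finite Morley rank. Let $Y\subset A$ be an irreducible subvariety in which $Y\cap\Lambda$ is Zariski dense. Then $Y$ is special, in the sense of the introduction with $\cK$ in place of $\Kbar$.
\end{thm}

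A set definable over $K$ has finite Morley rank as soon as each of its points generates a differential field of bounded transcendence degree over $K$. If $\cK\supset\Kbar$ and both $A$ and $Y$ are defined over $\Kbar$, then $Y$ is already special over $\Kbar$. Indeed, the algebraic subgroup and the homomorphism $\rho$ are defined over $\Kbar$ by rigidity, and the possible translations $a$ then form a non-empty closed subset of $A$ defined over $\Kbar$.

\section{Comparison with the universal family}\label{sec:universal}

In this section we make the choices on which our constants depend. The letter $c$ denotes positive constants depending only on $g$.

Consider the fine moduli space of principally polarized complex abelian varieties of dimension $g$ with a symplectic level $3$ structure. Let $\fA$ be the universal abelian scheme, with polarization $\lambda$ and Poincar\'e bundle $\mathcal P$, and put $M=(1,\lambda)^*\mathcal P^{\otimes2}$. This is a symmetric rigidified line bundle inducing $4\lambda$. On each fiber it is very ample and normally generated. We cover the moduli space by finitely many affine open subsets $T$ with the following properties.
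\begin{itemize}
\item[(i)] Each $T$ is the non-vanishing locus of a modular form in the Satake compactification. It has \'etale coordinates, and a fixed closed embedding into an affine space.
\item[(ii)] Over $T$, the direct image of $M$, the Lie algebra of $\fG$ and the vector part of $\fG$ are free.
\end{itemize}
A basis $(x_\alpha)$ of the direct image of $M$ embeds $\fA_T$ into $\PP^{N}\times T$, where $N=4^g-1$. The open subsets $\fA_\alpha=\{x_\alpha\neq0\}$ are affine. Hence the torsor $\fG\to\fA$ is trivial over them, and we fix isomorphisms
\begin{equation}\label{charts}
\fG|_{\fA_\alpha}\cong\fA_\alpha\times\Aff^g .
\end{equation}
We write $x$ for the affine coordinates on $\fA_\alpha$ and $y$ for the coordinates on $\Aff^g$.

We say that $(A,L)$ is in \emph{standard position} if we are given one of the sets $T$, a point $\tau\in T(K)$, and an isogeny $\phi\colon A\to A'=\fA_\tau$ over $K$ with $L=\phi^*M$.

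\begin{lem}\label{standard}
The pair $(A,L^{\otimes4})$ can be put in standard position over a finite extension of $K$ inside $K_S$.
\end{lem}

\begin{proof}
Dividing by a maximal isotropic subgroup of the kernel of the polarization of $L$ gives an isogeny $\phi$ to a principally polarized $A'$, such that the polarization of $A'$ pulls back to that of $L$. Since $L$ is symmetric, we have $\phi^*M\cong(L\otimes[-1]^*L)^{\otimes2}\cong L^{\otimes4}$. The points of $\ker\phi$ and of $A'[3]$ are defined over $K_S$, because $A$ has good reduction outside $S$.
\end{proof}

Assume that $(A,L)$ is in standard position. Let $E_\tau$ be the least effective divisor on $B$ that bounds the poles of the affine coordinates of $\tau$. Let $\cA'$ be the closure of $A'$ in $\PP^N\times B$, let $\pi\colon\cA\to B$ be the normalization of $\cA'$ in the function field of $A$, and let $\cL$ be the pullback of $\oo(1)$ to $\cA$. Then $(\cA,\cL)$ is a model of $(A,L)$, and $\cL$ is nef. Away from $\supp E_\tau$ the finite map $\cA\to\cA'$ is an isogeny of abelian schemes, and in particular it is \'etale.

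\begin{prop}\label{uniform}
(a) We have $\deg E_\tau\leq c\chi$.\\
(b) For every integral subvariety $Y\subset A$ of dimension $m$ we have
\[ \bigl|\hh_L(Y)-(\cL^{m+1}\cdot\bar Y)\bigr|\leq c\chi\deg_L Y . \]
(c) Let $b\in B$ and $H\geq0$. There is a positive integer $e_1\leq H+c\chi$ such that every non-zero section $s$ of $L$ with $h(s)\leq H$ extends, after multiplication by an element of $K^*$, to a global section of $\cL\otimes\pi^*\oo(e_1b)$.
\end{prop}

\begin{proof}
Because of its level structure, $A'$ is semistable. By the Arakelov inequality \cite{fa}, \cite{de}, its Hodge line bundle $\omega$ on $B$ has degree at most $g\chi/2$. A modular form of weight $k$ gives a global section of $\omega^{\otimes k}$, see \cite[Chapter~V]{fc}. By (i), the coordinates on $T$ are quotients of modular forms by a fixed power of the form that defines $T$. This proves (a).

For (b) we use the argument of Manin and Zarhin \cite{mz}. Under $[2]^*M\cong M^{\otimes4}$ the sections $[2]^*x_\alpha$ become quartic forms $\Phi_\alpha$ with coefficients in $\oo(T)$. They have no common zero on $\fA_T$. By the Nullstellensatz, a fixed power of each coordinate lies in the ideal that they generate in the homogeneous coordinate ring of $\fA_T$. Hence
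\[ \Bigl|\log\max_\alpha|\Phi_\alpha(x)|_v-4\log\max_\alpha|x_\alpha|_v\Bigr|\leq c\,\ord_vE_\tau \]
on $A'(\Kbar_v)$. By Tate's limit process, the canonical metric on $M$ and the metric defined by $\max_\alpha|x_\alpha|_v$ differ by at most $c\,\ord_vE_\tau$ on the logarithmic scale. Pulling back along $\phi$, we see that Proposition~\ref{compare} applies to $(\cA,\cL)$ with $\kappa_v=c\,\ord_vE_\tau$. Together with (a) this gives (b).

For (c), let $n_v$ be the least integer with $n_v\geq\log\sup\|s\|_v+\kappa_v$. As $\cA$ is normal, $s$ is a global section of $\cL\otimes\pi^*\oo(\sum n_vv)$. For $v\notin\supp E_\tau$ the fiber of $\cA$ is smooth and connected and $\kappa_v=0$, so that $n_v=\log\sup\|s\|_v$. It follows that $\sum n_v\leq H+c\chi$. Since $q\leq2\chi$, we can choose a positive integer $e_1\leq H+c\chi$, independent of $s$, for which $e_1b-\sum n_vv$ has degree at least $q$. By Riemann--Roch this divisor is linearly equivalent to an effective one.
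\end{proof}

\section{Poles of iterated derivatives}\label{sec:poles}

The next lemma allows us to differentiate on a finite covering, with a loss that does not depend on the degree of the covering.

\begin{lem}\label{poles}
Let $\psi\colon\cV\to\cV'$ be a finite surjective morphism of integral complex varieties, with $\cV$ normal. Let $R_0,R_1$ be effective Cartier divisors on $\cV'$ with $\supp R_0\subset\supp R_1$, and assume that $\psi$ is \'etale over the complement of $R_1$. Let $D$ be a $\cc$-linear derivation of $\cc(\cV')$ that maps $\oo_{\cV'}$ into $\oo_{\cV'}(R_0)$. Let $Z$ be a Cartier divisor on $\cV$ supported on $\psi^{-1}(R_1)$. Then the extension of $D$ to $\cc(\cV)$ maps
\[ H^0(\cV,\oo(Z))\quad\text{into}\quad H^0\bigl(\cV,\oo(Z+\psi^*R_0+\psi^*R_1)\bigr) . \]
\end{lem}

\begin{proof}
Since $\cV$ is normal, we may work in the local ring $O_2$ of a prime divisor. If this divisor does not lie above $R_1$, then $D$ preserves $O_2$, because derivations lift along \'etale maps.

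Suppose that it lies above $R_1$. Put $O_1=O_2\cap\cc(\cV')$, which is the local ring of a prime divisor on the normalization of $\cV'$. Let $\rho_0,\rho_1$ be local equations of $R_0,R_1$. Seidenberg's theorem \cite{se} says that a derivation of a noetherian domain containing $\qq$ preserves its integral closure. Therefore $\rho_0D$ preserves $O_1$, and $\delta=\rho_1\rho_0D$ maps $O_1$ into its maximal ideal.

Let $\varpi_1,\varpi_2$ be uniformizers of $O_1,O_2$, and let $w_i\in O_1$ lift a transcendence basis of the residue field. Then $\Omega^1_{O_2/\cc}$ is free on $d\varpi_2$ and the $dw_i$. As $\varpi_1$ is a unit times a positive power of $\varpi_2$, the forms $d\varpi_1/\varpi_1,dw_i$ generate the same $O_2$-module as the forms $d\varpi_2/\varpi_2,dw_i$. The derivation $\delta$ takes values in $O_2$ on the former, hence on the latter. We conclude that $\ord(\delta f)\geq\ord(f)$ for all $f\in\cc(\cV)$, which is the required bound.
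\end{proof}

\section{A B\'ezout inequality for invariant subvarieties}\label{sec:bezout}

This section contains our main auxiliary result. We will use the standard fact that if a derivation of a noetherian $\qq$-algebra preserves an ideal, then it preserves each minimal prime of that ideal. For an ideal $J$ in a noetherian local ring $(O,\mm)$ we write
\[ \cF(J)=\bigoplus_{n\geq0}J^n/\mm J^n \]
for its fiber ring. The closed fiber of the blow-up of $J$ is $\Proj\cF(J)$. If $J$ is $\mm$-primary, then $\dim\cF(J)=\dim O$.

\begin{lem}\label{spread}
Let $(O,\mm)$ be a noetherian local $\qq$-algebra of dimension $k\geq1$ with a derivation $D$. Let $f_1,\dots,f_l\in O$, and assume that the ideal $I$ generated by all $D^jf_i$ with $j\geq0$ is $\mm$-primary. Let $J\subset I$ be an ideal containing the $D^jf_i$ with $j<k$. Then $\dim\cF(J)\geq k$.
\end{lem}

\begin{proof}
The derivation preserves $I$, and hence $\mm$. It therefore acts on $\kappa=O/\mm$ and on $\cF(I)$. Choose a minimal prime $\mathfrak p$ of $\cF(I)$ such that $\cF(I)/\mathfrak p$ has dimension $k$. Then $D$ acts on the fraction field $\Omega$ of $\cF(I)/\mathfrak p$. This field has transcendence degree $k$ over $\kappa$. It is generated over $\kappa$ by the classes $\bar f_i$ of the $f_i$ in degree one, together with their derivatives.

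Let $\Omega_n\subset\Omega$ be the subfield generated over $\kappa$ by the $D^j\bar f_i$ with $j<n$, so that $\Omega_0=\kappa$ and $D\Omega_n\subset\Omega_{n+1}$. Suppose that $\Omega_{n+1}$ is algebraic over $\Omega_n$. Then the algebraic closure of $\Omega_n$ in $\Omega$ is stable under $D$ and contains the $\bar f_i$, so it is equal to $\Omega$. Thus the transcendence degree of $\Omega_n$ over $\kappa$ increases strictly until it reaches $k$. It follows that $k$ of the elements $D^jf_i$ with $j<k$ have algebraically independent classes in $\cF(I)$. These classes are the images of the corresponding classes under the $\kappa$-algebra homomorphism $\cF(J)\to\cF(I)$. Hence the latter are algebraically independent too.
\end{proof}

\begin{thm}\label{bezout}
Let $\cV\to B$ be a surjective morphism from an integral projective variety of dimension $d+1$. Let $V^\circ=\Spec R$ be an affine open subset of the generic fiber, and let $D$ be a derivation of $R$. Let $f_1,\dots,f_l\in R$ be non-zero, and let $I$ be the ideal generated by all $D^jf_i$. Let $Z$ be a nef Cartier divisor on $\cV$, with support disjoint from $V^\circ$, such that
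\[ D^jf_i\in H^0(\cV,\oo(Z))\qquad\text{for all $i$ and all $j<d$.} \]
Then we have
\[ \sum_W\bigl(Z^{\dim\bar W}\cdot\bar W\bigr)\leq(Z^{d+1}) , \]
where $W$ runs through the irreducible components of $V(I)$, and $\bar W$ is the closure of $W$ in $\cV$.
\end{thm}

\begin{proof}
Let $J\subset\oo_\cV$ be the base ideal of the sections $D^jf_i$, $j<d$, of $\oo(Z)$. Let $\beta\colon\tilde\cV\to\cV$ be its blow-up, and let $E$ be the effective Cartier divisor defined by $J\oo_{\tilde\cV}$. The divisor $Z'=\beta^*Z-E$ is base point free and $\beta$-ample.

Let $W$ be a component of $V(I)$, and let $k$ be its codimension. We have $1\leq k\leq d$ and $\dim\bar W=d+1-k$. By Lemma~\ref{spread}, applied to the local ring of $W$, the fiber of $\beta$ above the generic point of $W$ has a component of dimension at least $k-1$. The closure $E_W$ of that component lies in $E$ and has dimension at least $d$. Thus $E_W$ is an irreducible component of $E$, and it dominates $\bar W$ with generic fiber of dimension $k-1$. As $Z'$ is $\beta$-ample, the class $\beta_*(Z'^{\,k-1}\cdot E_W)$ is a positive integer multiple of $\bar W$.

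Different $W$ give different $E_W$, and both $\beta^*Z$ and $Z'$ are nef. As in \cite{el} we obtain
\[ \begin{split}
(Z^{d+1})&\geq(\beta^*Z)^{d+1}-Z'^{\,d+1}=\sum_{j=0}^d(\beta^*Z)^{d-j}\cdot Z'^{\,j}\cdot E\\
&\geq\sum_W(\beta^*Z)^{\dim\bar W}\cdot Z'^{\,d-\dim\bar W}\cdot E_W
\geq\sum_W\bigl(Z^{\dim\bar W}\cdot\bar W\bigr) . \qedhere
\end{split} \]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

In this section the letter $c$ denotes positive constants depending only on $g$ and $r$. Replacing $L$ and the $s_i$ by their fourth powers affects only these constants. By Lemma~\ref{standard} and the last paragraph of Section~\ref{sec:heights} we may therefore assume that $(A,L)$ is in standard position.

Choose $P_1,\dots,P_r\in A(K_S)$ such that every element of $\Gamma$ has a non-zero multiple in the group that they generate. As $A(K_S)$ is divisible and the height is quadratic, we may replace the $P_k$ by division points so as to have
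\begin{equation}\label{small}
\hh_L(P_k)\leq\chi .
\end{equation}
After a further finite extension inside $K_S$ we have $P_k\in A(K)$. This extension preserves (\ref{small}). From now on $K$ is fixed, and we use the notation of Section~\ref{sec:universal}.

Choose a non-constant $t\in K$ of degree at most $q+1$, and put $\partial=d/dt$. The divisor of zeros of $dt$ has degree at most $4q\leq8\chi$. We extend $\partial$ to $\Kbar$.

\subsection*{The vector field}
Put $G'=\fG_\tau$ and $G=A\times_{A'}G'$. Then $G$ is an extension of $A$ by a vector group, and $G\to G'$ is an isogeny. We write $p\colon G\to A$ for the projection, and we again write $\ell$ for the composite of $G\to G'$ with the homomorphism $\ell$ of Section~\ref{sec:vector}.

For each $k$ choose a chart $\fA_\alpha$ containing $\phi(P_k)$, and let $Q_k\in G(K)$ be the lift of $P_k$ with $y=0$ in (\ref{charts}). Put $\mu_k=\ell(Q_k)\in K^{2g}$. Let $E_k$ be the least effective divisor bounding the poles of the affine coordinates of $\phi(P_k)$. Its degree is $(\cL\cdot\bar P_k)$, which is at most $c\chi$ by (\ref{small}) and Proposition~\ref{uniform}(b). On the chart, each $\theta_j$ is a fixed polynomial $1$-form in $x$, $y$ and the coordinates of $T$. Therefore the poles of $Q_k^*\theta_j$ are bounded by $c(E_\tau+E_k)$. Dividing by $dt$ we find that
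\begin{equation}\label{mupoles}
\text{the poles of all entries of all $\mu_k$ are bounded by one divisor of degree $\leq c\chi$.}
\end{equation}

Let $z_1,\dots,z_r$ be coordinates on $\Aff^r$. We define a derivation $D$ of the structure sheaf of $G'\times\Aff^r$ by requiring that $D|_K=\partial$, that $Dz_k=0$, and that
\begin{equation}\label{defD}
Df=\sum_i\partial\bigl(u_i(\tau)\bigr)\,U_if+\sum_{j,k}z_k\,\mu_{kj}\,V_jf
\end{equation}
for local functions $f$ on $\fG$. This is consistent, since for $f\in\oo(T)$ the right hand side equals $\partial(f(\tau))$. The derivation lifts uniquely to the \'etale covering $G\times\Aff^r$.

Call a point $(Q,z)$ of $G\times\Aff^r$ with values in a differential field extension of $K$ \emph{horizontal} if evaluation at this point takes $D$ to the derivation of that field. As $G\to G'$ is \'etale, comparing (\ref{chain}) and (\ref{defD}) shows that $(Q,z)$ is horizontal if and only if
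\begin{equation}\label{horizontal}
\partial z=0\qquad\text{and}\qquad\ell(Q)=\sum_kz_k\mu_k .
\end{equation}

\begin{lem}\label{lifting}
(a) Every $P\in\Gamma$ is the image of a horizontal point of $(G\times\Aff^r)(\Kbar)$.\\
(b) Let $W$ be an irreducible locally closed subvariety of $(G\times\Aff^r)_{\Kbar}$ whose ideal is stable under $D$. Then the closure $Y$ of its image in $A_{\Kbar}$ is special.
\end{lem}

\begin{proof}
Write $nP=\sum n_kP_k$ with $n\geq1$, and choose a lift $Q\in G(\Kbar)$ of $P$. The kernel of $p$ is divisible, so we may adjust $Q$ to have $nQ=\sum n_kQ_k$. Since $\ell$ is a homomorphism, (\ref{horizontal}) holds with $z_k=n_k/n$. This proves (a).

For (b), let $\cK$ be a differential closure of $\Kbar$. Its field of constants is $\cc$. The horizontal points form a subgroup of $G(\cK)\times\cK^r$. The coordinates of such a point generate a field that is stable under $\partial$ and has transcendence degree at most $2g+r$ over $K$. Hence the image $\Lambda\subset A(\cK)$ of this subgroup is a definable group of finite Morley rank. The derivation $D$ makes $\Kbar(W)$ a differential extension of $\Kbar$, in which the generic point of $W$ is horizontal. As $\cK$ is differentially closed, every non-empty open subset of $W$ then contains a horizontal $\cK$-point, and the same holds for $W_\cK$ by the same argument. Thus $Y\cap\Lambda$ is Zariski dense in $Y$, and Theorem~\ref{buiumhrushovski} applies.
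\end{proof}

\subsection*{The derivatives of the equations}
Fix $b\in B$, and scale the $s_i$ as in Proposition~\ref{uniform}(c). The $4^g$ affine open sets $A_\alpha=\{\phi^*x_\alpha\neq0\}$ cover $A$, so it suffices to cover $X\cap\Gamma\cap A_\alpha$ for one index $\alpha$. By (\ref{charts}), the part of $G\times\Aff^r$ above $A_\alpha$ is
\[ V^\circ=A_\alpha\times\Aff^{g+r} . \]
It is an affine open subset of the generic fiber of the normal projective variety
\[ \cV=\cA\times\PP^{g+r} , \]
which has dimension $d+1$ with $d=2g+r$. Put $\cV'=\cA'\times\PP^{g+r}$, and let $\psi\colon\cV\to\cV'$ be the finite map. Let $\Delta$ be the effective Cartier divisor on $\cV'$ that is the sum of $\{x_\alpha=0\}$ and the hyperplane at infinity of $\PP^{g+r}$. We use the same letters for divisors and for their pullbacks.

By (\ref{defD}), the derivatives of the coordinates $x,y$ are polynomials of degree at most $c$ in $x,y,z$. By (\ref{mupoles}) and Proposition~\ref{uniform}(a) there is a divisor $E_0\geq E_\tau$ on $B$, of degree at most $c\chi$, that bounds the poles of their coefficients and the poles of the vector field $\partial$. Hence $D$ is induced by a rational vector field on $\PP^N\times\PP^{g+r}\times B$ whose poles are bounded by
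\[ R_0=a_0\Delta+E_0 \]
for a positive integer $a_0\leq c$. Let $R_1=\Delta+E_0+b$. The map $\psi$ is \'etale outside $R_1$, so Lemma~\ref{poles} applies.

The functions $f_i=s_i/\phi^*x_\alpha$ are global sections of $\oo(\Delta+e_1b)$ on $\cV$. By Lemma~\ref{poles} and induction, $D^jf_i$ is a global section of $\oo(\Delta+e_1b+jR_0+jR_1)$. Consequently all $D^jf_i$ with $j<d$ are global sections of $\oo(Z)$, where
\[ Z=a\Delta+E ,\qquad 1\leq a\leq c , \]
and $E$ is an effective divisor on $B$ whose degree $e$ we may take to satisfy
\begin{equation}\label{ebound}
\chi\leq e\leq c\,(H+\chi) .
\end{equation}
Let $F$ be the class of a fiber over $B$, and $\xi$ the hyperplane class of $\PP^{g+r}$. Then $Z$ is numerically equivalent to $a\cL+eF+a\xi$. It is nef, and its support is disjoint from $V^\circ$.

\subsection*{The intersection numbers}
Let $I\subset\oo(V^\circ)$ be the ideal generated by all $D^jf_i$. For a component $W$ of $V(I)$, let $Y_W\subset A$ be the closure of its image. Since $f_i\in I$, we have $Y_W\subset X$. A horizontal point at which the $f_i$ vanish lies in $V(I)$. By Lemma~\ref{lifting}(a), the $Y_W$ therefore cover $X\cap\Gamma\cap A_\alpha$. The geometric components of $V(I)$ have $D$-stable ideals. By Lemma~\ref{lifting}(b), the geometric components of the $Y_W$ are therefore special. We take them as the $Y_j$.

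Proposition~\ref{uniform}(b) and the equality $\hh_L(A)=0$ give $(\cL^{g+1})\leq c\chi\deg_LA$. Using $\chi\leq e$ we find
\begin{equation}\label{upper}
(Z^{d+1})=\binom{d+1}{g+1}a^{g+r}\Bigl(a^{g+1}(\cL^{g+1})+(g+1)a^ge\deg_LA\Bigr)\leq c\,e\deg_LA .
\end{equation}
On the other hand, let $m=\dim Y_W$. The pushforward of $\xi^{\dim W-m}\cdot\bar W$ to $\cA$ is a positive integer multiple of $\bar Y_W$. As $\cL$, $F$ and $\xi$ are nef, we obtain
\begin{equation}\label{lower}
\bigl(Z^{\dim\bar W}\cdot\bar W\bigr)\geq\bigl((\cL+eF)^{m+1}\cdot\bar Y_W\bigr)
=(\cL^{m+1}\cdot\bar Y_W)+(m+1)\,e\deg_LY_W .
\end{equation}
Theorem~\ref{bezout}, together with (\ref{upper}) and (\ref{lower}), yields
\[ \sum_W\Bigl((\cL^{\dim Y_W+1}\cdot\bar Y_W)+e\deg_LY_W\Bigr)\leq c\,e\deg_LA . \]
All terms on the left are non-negative. Dividing by $e$ gives $\sum_W\deg_LY_W\leq c\deg_LA$. Proposition~\ref{uniform}(b) and (\ref{ebound}) then give
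\[ \sum_W\hh_L(Y_W)\leq c\,e\deg_LA+c\chi\sum_W\deg_LY_W\leq c\,(H+\chi)\deg_LA . \]
Passing to geometric components and summing over $\alpha$, we arrive at (\ref{mainineq}). \qed

\section{Proofs of Corollary \ref{points} and Theorem \ref{fixed}}\label{sec:consequences}

\begin{proof}[Proof of Corollary \ref{points}]
Apply Theorem~\ref{main} to $\Gamma=\zz P$. As $P\in X^\circ$, the special subvariety $Y_j$ containing $P$ is the point $P$ itself. Heights are non-negative, so (a) follows.

For (b) we have $\deg_{\oo(\Theta)}A=g!$, and it suffices to show that the section $s$ defining $\Theta$ has $h(s)\leq c\chi$ with $c=c(g)$. Put $(A,\oo(4\Theta))$ in standard position, with $\phi$ an isomorphism. Then $s^{\otimes4}$ is a linear form in the $x_\alpha$. The linear forms that cut out four times a symmetric theta divisor on a fiber of $\fA_T$ form a closed subvariety $T'$ of $T\times\check{\PP}^N$ that is finite over $T$. On the affine variety $T'$ the tautological line bundle is generated by finitely many sections. Thus, up to a scalar, the coefficients of $s^{\otimes4}$ are values of fixed elements of $\oo(T')$. These are integral over $\oo(T)$, so the poles of the coefficients are bounded by $cE_\tau$. Proposition~\ref{uniform}(a) and the comparison of metrics in its proof give $h(s^{\otimes4})\leq c\chi$.
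\end{proof}

For Theorem~\ref{fixed} we need the function field version of Siegel's lemma.

\begin{lem}\label{siegel}
Let $V\subset K^n$ be a non-zero subspace of codimension $k$. Assume that $V\otimes\Kbar$ is cut out by linear forms of height at most $h_0$. Then $V$ contains a non-zero vector of height at most $kh_0/\dim V+q$.
\end{lem}

\begin{proof}
Let $\mathcal E\subset\oo_B^n$ be the subbundle with generic fiber $V$. The number $-\deg\mathcal E$ is the height of the exterior product of $k$ independent linear forms cutting out $V\otimes\Kbar$, so it is at most $kh_0$. By Riemann--Roch, a twist of $\mathcal E$ by a divisor of degree $\lfloor kh_0/\dim V\rfloor+q$ has a non-zero global section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Constants may now depend on $K$ and on $A\subset\PP^n_K$. Fix a set $S$ as in the introduction. The canonical metrics on $L$ differ from those defined by the projective coordinates by bounded amounts at finitely many places. Hence a form of degree $\nu$ and height at most $H$ that does not vanish on $A$ defines a section $s$ of $L^{\otimes\nu}$ with $h(s)\leq H+c\nu$.

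In (a) we may assume $X\neq A$, since $A^\circ$ is empty. Apply Corollary~\ref{points}(a) over the field $K(P)$, to the line bundle $L^{\otimes\nu}$ and the inverse image of $S$. After division by $[K(P):K]$ it reads
\[ \nu\,\hh_L(P)\leq c(g)\bigl(H+c\nu+2d(P)+\#S\bigr)\,\nu^g\deg_LA . \]
This proves (a).

For the other parts, choose $g+1$ of the coordinates that are algebraically independent in the homogeneous coordinate ring of $A$. Let $\mathcal M_\nu$ be the space of forms of degree $\nu$ in these coordinates. It has dimension $\binom{\nu+g}{g}$, and no non-zero element of it vanishes on $A$.

In (b), vanishing at $P$ is at most one linear condition on $\mathcal M_\nu$, of height at most $\nu(\hh_L(P)+c)$. Since $\binom{\nu+g}{g}-1\geq\nu^g/g!$, Lemma~\ref{siegel} gives a solution of height
\[ H\leq g!\,\nu^{1-g}\bigl(\hh_L(P)+c\bigr)+q . \]
The assumption $\hh_L(P)\geq\nu^g$ now gives (b).

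For (c), put $\delta=\deg_LX$ and $h(X)=(\oo(1)^{m+1}\cdot\bar X)$, where $\bar X$ is the closure of $X$ in $\PP^n\times B$. Proposition~\ref{compare} gives $h(X)\leq\hh_L(X)+c\delta$. Cutting $X$ with $m$ general hyperplanes with complex coefficients produces $\delta$ points whose Weil heights have sum at most $h(X)$, and which avoid any given proper closed subset of $X$. So the points of Weil height at most $h(X)/\delta$ are Zariski dense in $X$. The subspace $V\subset\mathcal M_\nu$ of forms vanishing on $X$ is therefore cut out by linear forms of height at most $\nu h(X)/\delta$.

By Chardin's bound for Hilbert functions \cite{ch}, the codimension of $V$ is at most $\delta\binom{\nu+m}{m}$. For $\nu=\lceil g(2\delta)^{1/(g-m)}\rceil$ this is at most half of $\dim\mathcal M_\nu$. Lemma~\ref{siegel} then gives a form of degree $\nu$ and height at most $\nu h(X)/\delta+q$ whose zero locus $X'$ in $A$ satisfies $X\subset X'\subsetneq A$. Since $A$ is geometrically simple and not isotrivial, its only special subvariety of positive dimension is $A$ itself. Hence $X(K)\subset(X')^\circ$, and part (a) gives
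\[ \hh_L(P)\leq c\,\nu^g\Bigl(\frac{h(X)}{\delta}+1\Bigr)\leq c\,\delta^{m/(g-m)}\bigl(\hh_L(X)+\delta\bigr) \]
for all $P\in X(K)$.
\end{proof}

\end{document}
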